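\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\re}{\mathsf{Re}\,}
\newcommand{\im}{\mathsf{Im}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ran}{\mathrm{ran}\,}

\begin{document}
\title[Local solvability at double characteristics of saddle type]{On the local solvability of operators with real principal symbol and double characteristics of saddle type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask when an operator with real principal symbol and double characteristics is locally solvable for every choice of the lower order terms. We prove that this is so when no simple bicharacteristic stays over the point and the Hamilton map at each double characteristic has an eigenvalue off the imaginary axis (with a spectral gap, if there are infinitely many double rays). No hyperbolicity, factorization or smoothness of the double set is assumed. With finitely many double rays the loss is $1+\varepsilon$ derivatives, and the $\varepsilon$ cannot in general be removed. Conversely, at a nonresonant symplectic double characteristic with purely imaginary spectrum, some lower order term destroys solvability. On contact manifolds this gives a necessary and sufficient condition for almost every principal part, and a variable coefficient version of a theorem of M\"uller and Ricci.
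\end{abstract}
\maketitle

\section{Introduction}\label{secIntro}

This paper is about differential operators $P$ of order $m\geq2$, with smooth complex coefficients on an open set $\Omega\subset\R^n$, whose principal symbol $p$ is real. The guiding examples have the form
\begin{equation}\label{eqP}
P=\sum_{j,k=1}^NX_j^*a_{jk}X_k+X_{N+1}+iX_0+a_0,
\end{equation}
where
\begin{itemize}
\item $iX_0,\ldots,iX_{N+1}$ are smooth real vector fields;
\item $A=(a_{jk})$ is a smooth real symmetric matrix, of any signature;
\item $a_0$ is a smooth complex-valued function.
\end{itemize}

An operator of real principal type is locally solvable whatever its lower order terms are \cite{DH}. We want to know which symbols with double characteristics keep this property, and we call them \textit{strongly solvable}. For the Cauchy problem the corresponding question has a classical answer, effective hyperbolicity \cite{IP,Me,Ni,Iw}. We show that the same invariant governs local solvability, for operators that need not be hyperbolic.

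Call a double characteristic a \textit{saddle} if its Hamilton map has an eigenvalue off the imaginary axis. In their simplest form our results read as follows.

\smallskip
\textit{Suppose that no simple bicharacteristic stays over $x_0$, and that there are finitely many double rays over $x_0$. If all of them are saddles, then every operator with principal symbol $p$ is locally solvable at $x_0$, with a loss of $1+\varepsilon$ derivatives for every $\varepsilon>0$. If one of them is a nonresonant symplectic center, as defined in Section \ref{secCenter}, then some operator with principal symbol $p$ is not locally solvable at $x_0$.}
\smallskip

The positive result also holds semiglobally, and for infinitely many double rays under a spectral gap condition.

Our starting point is the work of Federico and Parmeggiani \cite{FP2} (see also \cite{CCP,FP1,F}). They treat operators of the form \eqref{eqP} with $A$ diagonal, either when $A$ is a multiple of the identity that changes sign, or when the $X_j$ have a common first integral. The latter assumption excludes bracket generating systems, and both results restrict $X_0$ and $X_{N+1}$. Conditions on the subprincipal symbol are also required in \cite{Pop}, in the results for involutive characteristics \cite{MU,D}, and in the transversally elliptic theory \cite{Sj}, \cite[Ch.~22]{Ho}.

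The positive results known to us that allow arbitrary first order terms rely on a special structure. They concern effectively hyperbolic operators, products of two real factors with nonzero Poisson bracket \cite{Ha}, and invariant operators on groups. The last case is the closest to ours. M\"uller and Ricci \cite{MR1,MR2} classified the locally solvable homogeneous left-invariant second order operators with real principal part on two-step nilpotent groups (see also \cite{BFM}). On the Heisenberg group, solvability can fail only if the Hamilton map has purely imaginary spectrum. Their proofs rest on representation theory. M\"uller's nonsolvability theorems for variable coefficients \cite{Mu} concern non-real principal symbols.

We regard the double characteristics as a trapped set for the Hamilton flow. The use of an escape function built from the stable and unstable manifolds, together with the uncertainty principle, comes from the theory of normally hyperbolic trapping \cite{GS,WZ,NZ,Dy,HV,J}. There the trapped set is a symplectic manifold on which $dp\neq0$, and the subprincipal symbol is restricted. Here it is an arbitrary compact set on which $dp=0$, and the relevant invariant manifolds are only Lipschitz. Also, a compactly supported function is controlled on the incoming and the outgoing side at once. This allows a multiplier that dominates any subprincipal symbol.

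\begin{definition}\label{defSolv}
We say that $P$ is {\rm locally solvable} at $x_0$ if $C_0^\infty(U)\subset P\mathcal D'(U)$ for some open $U\ni x_0$. Following \cite{FP1}, $P$ is {\rm $H^s$ to $H^{s'}$ locally solvable} at $x_0$ if, for some such $U$, every $f\in H^s_{\rm loc}(\Omega)$ equals $Pu$ in $U$ for some $u\in H^{s'}_{\rm loc}(\Omega)$. The {\rm loss} is then $m+s-s'$. The symbol $p$ is {\rm strongly solvable} at $x_0$ if all differential operators with principal symbol $p$ are locally solvable at $x_0$.
\end{definition}

Some notation is needed. We write $\|\cdot\|_s$ for the $H^s$ norm, $a^w$ for the Weyl quantization, and $\#$ for the composition of Weyl symbols. The Weyl symbol of $P$ is $p+\sub(P)$ modulo terms of order $m-2$. In $T^*\Omega\setminus0$ we put
$$\Sigma=\{p=0\},\qquad\Sigma_2=\{p=0,\ dp=0\}.$$
For $\rho\in\Sigma_2$ we put $Q_\rho(Y)=\frac12\langle p''(\rho)Y,Y\rangle$ and let $F_\rho$ be the differential of $H_p$ at $\rho$. Thus $F_\rho$ is twice the Hamilton map of \cite{Ho}. Its spectrum is symmetric with respect to both axes.

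Section \ref{secSaddle} contains the solvability result, Theorem \ref{thmSaddle}, and Section \ref{secExS} illustrates it. Section \ref{secCenter} contains the converse, Theorem \ref{thmCenter}. In Section \ref{secExC} the two are combined on contact manifolds.

\section{The saddle case}\label{secSaddle}

Fix a compact set $K\subset\Omega$ and let
$$\Gamma=\{(x,\xi)\in\Sigma_2;\ x\in K,\ |\xi|=1\}.$$
The hypotheses of this section are the following.
\begin{itemize}
\item[(H1)] Every maximal integral curve of $H_p$ in $\Sigma\setminus\Sigma_2$ has a point over $\Omega\setminus K$.
\item[(H2)] $\Gamma$ is the disjoint union of compact, possibly empty, sets $\Gamma_0$ and $\Gamma_1$. On $\Gamma_1$ one has $\im\sub(P)\neq0$. On $\Gamma_0$ there is a continuous function $\mu>0$ such that $F_\rho$ has no eigenvalue with real part $\mu(\rho)$, and at least one with larger real part.
\end{itemize}
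For $\rho\in\Gamma_0$ let $\lambda(\rho)$ be the least real part of an eigenvalue of $F_\rho$ that exceeds $\mu(\rho)$. This is a continuous function. We set
$$\kappa_0=\max_{\Gamma_0}\frac{|\im\sub(P)|}{2\lambda}\qquad(\kappa_0=0\text{ if }\Gamma_0=\emptyset).$$

\begin{remark}\label{remH1}
When $K=\{x_0\}$, (H1) holds if $\partial_\xi p\neq0$ at the simple characteristics over $x_0$. It cannot be omitted: Kannai's nonsolvable operator $\partial_t+t\partial_x^2$ \cite{Ka} satisfies (H2) with $\Gamma_1=\Gamma$.
\end{remark}

\begin{remark}\label{remH2}
With $\Gamma_0=\Gamma$, (H2) involves $p$ only. It then holds if $\Gamma$ is a finite set of saddles. It also holds if the number of eigenvalues with positive real part is positive and locally constant on $\Gamma$.

If $K=\{x_0\}$, (H1) holds and $\Gamma$ consists of saddles, then $p(x_0,\cdot)\not\equiv0$. Otherwise the fiber would be invariant under $H_p$, hence contained in $\Sigma_2$. Then $\ker F_\rho$ would contain a Lagrangian subspace, and $F_\rho^2=0$.
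\end{remark}

\begin{theorem}\label{thmSaddle}
Assume (H1) and (H2). Let $s\in\R$ and $\kappa>\kappa_0$, or $\kappa=0$ if $\Gamma_0=\emptyset$.
\begin{itemize}
\item[(i)] There is a compact neighborhood $K'$ of $K$ such that $Pu=f$ can be solved in the interior of $K'$, with $u\in H_{\rm loc}^{s+m-1-\kappa}(\Omega)$, for all $f$ in a subspace of finite codimension of $H^s_{\rm loc}(\Omega)$.
\item[(ii)] If $K=\{x_0\}$ and $p(x_0,\cdot)\not\equiv0$, then $P$ is $H^s$ to $H^{s+m-1-\kappa}$ locally solvable at $x_0$. In particular $p$ is strongly solvable at $x_0$ when one can take $\Gamma_0=\Gamma$.
\item[(iii)] If $K=\{x_0\}$ and $\Gamma$ is a finite set of saddles, the conclusion of (ii) holds for every $\kappa>0$, whatever the lower order terms. It holds for $\kappa=0$ if and only if $\im\sub(P)\neq0$ on $\Gamma$.
\end{itemize}
\end{theorem}

The set $\Gamma_1$ is handled by a standard argument (compare \cite{MU}). The new part concerns $\Gamma_0$.

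We first reduce to order one. Let $\Lambda=\jp D$, let $\chi_K\in C_0^\infty(\Omega;\R)$ equal $1$ near $K$, and write
$$L=\Lambda^{-s-m+1}\chi_KP^*\Lambda^s=(q+q_0)^w.$$
Here $q\in S^1_{1,0}$ is real and equals $\chi_K|\xi|^{1-m}p$ for $|\xi|\geq1/2$, and $q_0\in S^0_{1,0}$ is classical. Let $\beta$ be the leading part of $\im q_0$. Since $p$ and $dp$ vanish on $\Sigma_2$, at every $\rho\in\Gamma$ the differential of $H_q$ is $F_\rho$ and $\beta(\rho)=-\im\sub(P)(\rho)$.

A property of symbols is said to hold \textit{near} $\Gamma_i$ if it holds for large $|\xi|$ in a conic neighborhood of $\Gamma_i$. The theorem will follow from the next estimate.

\begin{proposition}\label{propKey}
For $i=0,1$ there is $e_i\in S^0_{1,0}$, vanishing near $\Gamma_i$, such that
\begin{equation}\label{eqKey}
\|v\|_0\leq C\bigl(\|Lv\|_\kappa+\|e_i^wv\|_\kappa+\|v\|_{-1}\bigr),\qquad\forall v\in\mathcal S(\R^n).
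\end{equation}
\end{proposition}

Its proof requires three lemmas. The first is a center-stable manifold theorem, of the kind found in \cite{CLY,BCr}, and we prove the version we need. Recall that $\phi$ is \textit{strictly differentiable} at $\rho$ if $\phi(z)-\phi(z')=d\phi(\rho)(z-z')+o(|z-z'|)$ as $z,z'\to\rho$. The differential is automatically continuous on the set of such points.

\begin{lemma}\label{lemGraph}
Let $V$ be a smooth vector field, with flow $\Phi_t$ and differential $V'$, defined near a compact set $\Gamma_0\subset\R^{2n}$ on which it vanishes. Suppose that $V'(\rho)$ satisfies the spectral condition in (H2), and define $\lambda$ as above. Let $E_\rho$ be the spectral subspace of $V'(\rho)$ for the eigenvalues with real part less than $\mu(\rho)$. Let $\lambda_0<\lambda$ be continuous on $\Gamma_0$.

Then there is a compactly supported Lipschitz map $\phi$, with values in some $\R^l$, such that for every $\rho\in\Gamma_0$:
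\begin{itemize}
\item[(a)] $\phi(\rho)=0$, $\phi$ is strictly differentiable at $\rho$, and $\ker d\phi(\rho)=E_\rho$;
\item[(b)] for some matrix $B_\rho$ with symmetric part $\geq\lambda_0(\rho)I$,
$$\phi(\Phi_tz)=\phi(z)+t\bigl(B_\rho\phi(z)+o(|\phi(z)|)\bigr)\quad\text{as }(t,z)\to(0,\rho).$$
\end{itemize}
\end{lemma}

\begin{proof}
\textit{Step 1: cones.} Extend $\mu$ continuously. Near $\Gamma_0$, the spectral projection $\Pi(z)$ of $V'(z)$ for the eigenvalues with real part greater than $\mu(z)$ is smooth. Put $\Pi'=I-\Pi$. We measure vectors with a smooth field of scalar products, dominating the Euclidean one, for which $\Pi$ is orthogonal and
$$\langle V'v,v\rangle\geq(\mu+c)|v|^2\ \text{ on }\ran\Pi,\qquad\langle V'v,v\rangle\leq(\mu-c)|v|^2\ \text{ on }\ker\Pi,$$
where $c$ is a constant with $0<c<\mu$. Such products exist locally by Lyapunov's lemma, and are glued by a partition of unity.

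Let $U_r=\{z;\ \dist(z,\Gamma_0)<r\}$ and take $0<\varepsilon\ll r\ll1$. The constants below do not depend on $r$ or $\varepsilon$. Choose $\chi\in C_0^\infty(U_\varepsilon;[0,1])$, equal to $1$ near $\Gamma_0$, with $|d\chi|\,\dist(\cdot,\Gamma_0)\leq r$. A slowly varying function of the logarithm of a regularized distance will do. In Steps 1 and 2, orbits are those of
$$\widetilde V=\Pi V+\chi\Pi'V.$$
Since $|V|\leq C\,\dist(\cdot,\Gamma_0)$, on $U_{3r}$ we have
$$\widetilde V'=\Pi V'+\chi\Pi'V'+O(r),\qquad(\Pi V)'=\Pi V'+O(r).$$

Let $z(t)$ be an orbit in $U_{2r}$. Let $v(t)$ be either a solution of the variational equation along it, or the difference from another orbit, with $|v|\leq r$. As $\dot z=O(r)$ and $0\leq\chi\leq1$,
$$\frac d{dt}|\Pi v|\geq(\mu+c)|\Pi v|-Cr|v|,\qquad\frac d{dt}|\Pi'v|\leq(\mu-c)|\Pi'v|+Cr|v|.$$
Hence the cone $\mathcal C=\{|\Pi v|\geq|\Pi'v|\}$ is forward invariant, and in it $|\Pi v|$ grows at least like $e^{ct}$.

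This applies to $v=\widetilde V$. We have $|\Pi'\widetilde V|\leq C_1\varepsilon$, and $\Pi'\widetilde V=0$ off $U_\varepsilon$. So $\widetilde V\in\mathcal C$ off $U_\varepsilon$, and also where $|\Pi V|\geq C_1\varepsilon$. We draw the following conclusion.
\begin{itemize}
\item[($*$)] If an orbit lies in $U_{2r}$ for $0\leq t\leq T$, and $|\Pi V|\leq C_1\varepsilon$ at time $T$, then this bound holds on all of $[0,T]$. After its first time outside $U_\varepsilon$ the orbit has length $O(\varepsilon)$. In particular it stays in $U_{3r/2}$ if it starts in $U_r$.
\end{itemize}

\textit{Step 2: an invariant graph.} Let $W$ be the set of points of $U_r$ whose forward orbit stays in $U_{2r}$ and satisfies $|\Pi V|\leq C_1\varepsilon$ at all times. It contains $\Gamma_0$, and by ($*$) it is invariant within $U_r$ in both time directions.

The difference $v$ of two points of $W$, with $0<|v|\leq r$, is never in $\mathcal C$. Otherwise $v(t)$ would grow within $\mathcal C$ until $|v|=r$. At that time the values of $\Pi V$ at the two points would differ by at least $cr/2$, whereas both are $O(\varepsilon)$.

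Fix $\rho\in\Gamma_0$ and write $z=\rho+z_++z_0$, with $z_+\in\ran\Pi(\rho)$ and $z_0\in E_\rho$. Consider the box $|z_+|,|z_0|\leq r_1$, where $r_1$ is a small fixed multiple of $r$. There $\Pi V=V'(\rho)z_++O(rr_1)$, so $|\Pi V|\leq C_1\varepsilon$ forces $|z_+|\leq r_1/2$.

Fix $z_0$. Let $\mathcal I$ be the set of $T\geq0$ such that, for some $z_+$ in the box, the orbit of $z$ stays in $U_{2r}$ up to time $T$ and ends at a zero of $\Pi V$. The contraction principle gives $0\in\mathcal I$. By ($*$), such orbits stay in $U_{3r/2}$ and have $|z_+|\leq r_1/2$, so $\mathcal I$ is closed. The derivative of the endpoint with respect to $z_+$ is injective with range in $\mathcal C$, and $(\Pi V)'$ annihilates no nonzero vector of $\mathcal C$. So $\mathcal I$ is open, by the implicit function theorem for the section $\Pi V$ of $\ran\Pi$. Thus $\mathcal I=[0,\infty)$, and letting $T\to\infty$ we find a point of $W$ with the given $z_0$. Since its secants avoid $\mathcal C$, in the box $W$ is a Lipschitz graph $z_+=\gamma(z_0)$.

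Let $v$ be a limit of unit secants of $W$ whose endpoints tend to $\rho'\in\Gamma_0$. By invariance, at $\rho'$ we have $|\Pi e^{tV'}v|\leq|\Pi'e^{tV'}v|$ for all $t\geq0$. This forces $v\in E_{\rho'}$. Consequently
$$\phi_\rho(z)=z_+-\gamma(z_0)$$
is strictly differentiable at every $\rho'\in\Gamma_0$ interior to the box, with $\ker d\phi_\rho(\rho')=E_{\rho'}$. Near $\rho'$, $|\phi_\rho|$ is comparable to $\dist(\cdot,W)$.

\textit{Step 3: the map $\phi$.} Near $\Gamma_0$ we have $\widetilde V=V$. For $z$ near $\rho'$ put $z^*=z-\phi_\rho(z)\in W$. As $(t,z)\to(0,\rho')$,
$$\Phi_tz=\Phi_tz^*+\phi_\rho(z)+t\bigl(V'(\rho')+o(1)\bigr)\phi_\rho(z).$$
Now $\phi_\rho(\Phi_tz^*)=0$, and $\phi_\rho$ commutes with translations in $z_+$. Strict differentiability therefore gives
$$\phi_\rho(\Phi_tz)=\phi_\rho(z)+t\bigl(d\phi_\rho(\rho')V'(\rho')+o(1)\bigr)\phi_\rho(z).$$
The endomorphism $d\phi_\rho(\rho')V'(\rho')$ of $\ran\Pi(\rho)$ is continuous in $\rho'$, and for $\rho'=\rho$ it is the restriction of $V'(\rho)$. In a suitable basis its symmetric part is thus $\geq\lambda_0(\rho')I$ for all $\rho'\in\Gamma_0$ in a neighborhood $O_\rho$ of $\rho$.

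Cover $\Gamma_0$ by finitely many $O_{\rho_j}$. Take $0\leq\chi_j\in C_0^\infty(O_{\rho_j})$ with $\sum\chi_j>0$ on $\Gamma_0$, and put $\phi=(\chi_j\phi_{\rho_j})_j$. Then (a) holds. Near $\Gamma_0$, $|\phi|$ is comparable to $\dist(\cdot,W)$, and $V\chi_j$ vanishes on $\Gamma_0$. So (b) holds with a block diagonal matrix, in which we take $\lambda_0I$ for the blocks of $\phi$ that vanish near the point.
\end{proof}

We apply the lemma to $\pm V$, where $V=H_q-(H_q\log|\xi|)\,\xi\cdot\partial_\xi$ is the projection of $H_q$ along the rays. Both $V'(\rho)$ and $F_\rho$ annihilate the radial vector, and they agree modulo it. So they have the same eigenvalues, and the same spectral subspaces for half-planes containing $0$.

Restrict the two resulting maps to $|\xi|=1$ and extend them with homogeneity of degree $0$. We obtain maps $\phi_\pm$ such that, almost everywhere as $(x,\xi/|\xi|)\to\rho\in\Gamma_0$,
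\begin{equation}\label{eqPhi}
H_q\phi_\pm=\pm B_\rho^\pm\phi_\pm+o(|\phi_\pm|),\qquad\langle B^\pm_\rho t,t\rangle\geq\lambda_0(\rho)|t|^2.
\end{equation}
By compactness $|H_q\phi_\pm|\leq C|\phi_\pm|$ near $\Gamma_0$.

Let $E^\pm$ be the spectral subspace of $F_\rho$ for the eigenvalues $\zeta$ with $\pm\re\zeta>\mu(\rho)$. These two spaces are isotropic and in symplectic duality. The kernel of $d\phi_\pm(\rho)$ is the symplectic orthogonal of $E^\mp$, so the Hamilton vectors of its components span $E^\mp$. Therefore, with $c_0>0$ independent of $\rho$ by compactness:
\begin{itemize}
\item[($**$)] The components of $d\phi_+(\rho)$ Poisson commute, and so do those of $d\phi_-(\rho)$. Some component of the first and some component of the second have a bracket of modulus at least $c_0$.
\end{itemize}

We shall use the Weyl calculus \cite[Ch.~18]{Ho} of the metric
$$g=\jp\xi|dx|^2+\jp\xi^{-1}|d\xi|^2.$$
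Two facts should be recalled, for an admissible weight $M$.
\begin{itemize}
\item If $G\in S(M,g)$, then modulo $S(M\jp\xi^{-1/2},g)$ one has $q\#G-G\#q=-iH_qG$ and $q_0\#G=G\#q_0=q_0G$ \cite[Thm.~18.5.5]{Ho}.
\item There are $b\in S(M,g)$ and $b'\in S(M^{-1},g)$ with $b\#b'=b'\#b=1$ (Bony and Chemin \cite{BC}; see also \cite[Sec.~2.6]{L}).
\end{itemize}
For $Z=(x,\xi)$ and $Y=(y,\eta)$ define the affine symplectic map
$$T_ZY=(x+\jp\xi^{-1/2}y,\ \xi+\jp\xi^{1/2}\eta).$$
From now on $Z\to\rho$ means that $|\xi|\to\infty$ and $(x,\xi/|\xi|)\to\rho$.

Let $\tilde\phi_\pm$ be $\jp\xi^{1/2}\phi_\pm$, cut off smoothly near $\xi=0$, and put
$$w_\pm=1+|\tilde\phi_\pm|,\qquad w=w_++w_-\leq C\jp\xi^{1/2}.$$
The $\tilde\phi_\pm$ have bounded gradient with respect to $g$, so these weights are admissible. Take an even $\chi_1\in C_0^\infty(\{|Y|<1/2\})$ with integral $1$, and set
$$\psi_\pm(Z)=\int\tilde\phi_\pm(T_ZY)\chi_1(Y)\,dY.$$

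\begin{lemma}\label{lemReg}
The difference $\psi_\pm-\tilde\phi_\pm$ is bounded, and the derivatives of $\psi_\pm$ of positive order obey the estimates of $S(1,g)$. Near $\Gamma_0$, $H_q\psi_\pm$ obeys the estimates of $S(w_\pm,g)$. As $Z\to\rho\in\Gamma_0$,
\begin{gather}
\psi_\pm(T_ZY)-\tilde\phi_\pm(Z)\longrightarrow d\phi_\pm(\rho)Y\quad\text{locally uniformly in }Y,\label{eqLin}\\
H_q\psi_\pm=\pm B^\pm_\rho\psi_\pm+o(w_\pm).\label{eqPsi}
\end{gather}
\end{lemma}

\begin{proof}
We drop the signs from the indices. With $T_ZY$ as the variable of integration, all derivatives in $Z$ fall on a smooth kernel, which has integral $1$ and bounded derivatives with respect to $g$. On its support $\tilde\phi-\tilde\phi(Z)$ is bounded. This proves the first assertion.

By Lemma \ref{lemGraph}(a), $d(\tilde\phi\circ T_Z)\to d\phi(\rho)$ in $L^\infty_{\rm loc}$ as $Z\to\rho$. Since $\chi_1$ is even, \eqref{eqLin} follows.

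Put $\tau=\frac12H_q\log\jp\xi$. The chain rule gives
\begin{gather*}
H_q\psi(Z)=\int(H_q\tilde\phi)(T_ZY)\chi_1(Y)\,dY+\int d(\tilde\phi\circ T_Z)(Y)\,\mathcal R(Z,Y)\chi_1(Y)\,dY,\\
\mathcal R(Z,Y)=H_{q\circ T_Z}(0)-H_{q\circ T_Z}(Y)+\tau(Z)(-y,\eta).
\end{gather*}
As $q\in S^1_{1,0}$, for $|Y|\leq1/2$ the function $\mathcal R$ is bounded, with all its derivatives in $Y$ and all its $g$-derivatives in $Z$. Moreover $H_q\tilde\phi=O(|\tilde\phi|)$ near $\Gamma_0$. The same change of variables then gives the estimates for $H_q\psi$.

As $Z\to\rho$ we have $\tau\to0$ and $\mathcal R\to-F_\rho Y$. So the second integral tends to $0$, because $\chi_1$ is even. By \eqref{eqPhi}, the first equals $\pm B_\rho^\pm\psi(Z)+o(w_\pm(Z))$.
\end{proof}

As in the proof of Melin's inequality \cite[Ch.~22]{Ho}, positivity will be tested on localized operators. Let $a\in S(M,g)$ and $Z_\nu\to\rho\in\Gamma_i$. The functions $a_\nu=M(Z_\nu)^{-1}a\circ T_{Z_\nu}$ satisfy
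$$|\partial_y^\alpha\partial_\eta^{\alpha'}a_\nu|\leq C_{\alpha\alpha'}\jp Y^{N_0}\jp\eta^{|\alpha|/2+|\alpha'|},$$
with $N_0$ fixed. A subsequence converges in $C^\infty$. We call its limit $a_\infty$ a \textit{limit symbol} of $a$ at $\Gamma_i$.

Along a common subsequence,
\begin{equation}\label{eqMult}
(a\#b)_\infty=a_\infty\#b_\infty.
\end{equation}
Indeed, $\#$ is invariant under $T_Z$. In the oscillatory integral for $a_\nu\#b_\nu$, integrate by parts a fixed large number of times in the two $\eta$ variables, and many more times in the two $y$ variables. The above bounds then give dominated convergence.

\begin{lemma}\label{lemPos}
Let $a\in S(1,g)$ be real. Suppose that, for some $c>0$, $a_\infty^w\geq c$ for all its limit symbols at $\Gamma_i$. Then $a^w\geq c'-(a')^w$ for some $c'>0$ and some real $a'\in S(1,g)$ vanishing near $\Gamma_i$.
\end{lemma}

\begin{proof}
The limit symbols are bounded in $S(1,|dY|^2)$, so $c\leq a_\infty^w\leq C_0$ for some $C_0\geq2c$. Put $t=1-a/C_0$ and $\vartheta=1-c/C_0$. Then $\|t_\infty^w\|\leq\vartheta<1$.

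Let $t_j=t\#\cdots\#t$, with $j$ factors. By \eqref{eqMult} and Leibniz' rule, its limit symbols satisfy
$$\|(\partial^\alpha t_{j,\infty})^w\|\leq C_\alpha j^{|\alpha|}\vartheta^{j}.$$
The supremum of a symbol is bounded by the operator norms of finitely many of its derivatives (Beals' lemma; see \cite[Sec.~8.1]{Z}). Hence each derivative of the $t_{j,\infty}$ tends to $0$ uniformly as $j\to\infty$.

By the definition of limit symbols, for a large even $j$ any prescribed finite number of $g$-derivatives of $t_j$ are then as small as we please near $\Gamma_i$. Choose $\theta\in S^0_{1,0}$, $0\leq\theta\leq1$, equal to $1$ near $\Gamma_i$ and supported where this holds. Its $g$-derivatives of positive order are small if it is supported where $|\xi|$ is large enough. The $L^2$ continuity theorem then gives $\|(\theta t_j)^w\|\leq1/2$.

Since $j$ is even, $1-x\geq(1-x^j)/j$ for all real $x$. By the spectral theorem,
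$$a^w=C_0(1-t^w)\geq\frac{C_0}j(1-t_j^w)\geq\frac{C_0}j\Bigl(\frac12-((1-\theta)t_j)^w\Bigr).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{propKey}]
We begin with $\Gamma_0$. Put $k=2\kappa$, so that $k\lambda>|\beta|$ on $\Gamma_0$. Choose $c>0$ so small that $\lambda_0=(|\beta|+c)/k<\lambda$ there, and construct $\psi_\pm$ with this $\lambda_0$.

Let $\theta\in S^0_{1,0}$ be real, equal to $1$ near $\Gamma_0$, and supported where the estimates of Lemma \ref{lemReg} hold. With $\delta>0$ to be fixed below, our multiplier is
$$G=\theta\,\bigl((\delta^2+|\psi_+|^2)^k-(\delta^2+|\psi_-|^2)^k\bigr)\in S(w^{2k},g).$$
We have
\begin{equation}\label{eqComm}
2\,\im(Lv,G^wv)=(a^wv,v),
\end{equation}
where $a$ is real and equals $H_qG+2(\im q_0)G$ modulo $S(w^{2k}\jp\xi^{-1/2},g)$. By Lemma \ref{lemReg}, $a\in S(w^{2k},g)$, and as $Z\to\rho\in\Gamma_0$,
\begin{gather}
a=\Theta_+(\psi_+)+\Theta_-(\psi_-)+o(w^{2k}),\label{eqa}\\
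\Theta_\pm(t)=2k(\delta^2+|t|^2)^{k-1}\langle B^\pm_\rho t,t\rangle\pm2\beta(\rho)(\delta^2+|t|^2)^k.\notag
\end{gather}
The choice of $\lambda_0$ gives, with $C$ independent of $\rho$ and $\delta$,
\begin{equation}\label{eqTheta}
\Theta_\pm(t)\geq2c(\delta^2+|t|^2)^k-2k\lambda_0\delta^2(\delta^2+|t|^2)^{k-1}\geq c|t|^{2k}-C\delta^{2k}.
\end{equation}

Take $b\in S(w^k,g)$ and $b'\in S(w^{-k},g)$ with $b\#b'=b'\#b=1$. We claim that, if $\delta$ is small, there is $c_1>0$ such that all limit symbols at $\Gamma_0$ satisfy
\begin{equation}\label{eqClaim}
(a_\infty^wv,v)\geq c_1\|b_\infty^wv\|_0^2,\qquad\forall v\in\mathcal S(\R^n).
\end{equation}
Passing to a subsequence, we have two cases.

Suppose that $w(Z_\nu)\to\infty$. Then $\psi_\pm\circ T_{Z_\nu}/w(Z_\nu)$ tend to constant vectors $t_\pm$, with $|t_+|+|t_-|=1$. By \eqref{eqa} and \eqref{eqTheta}, $a_\infty$ is a constant, at least $c(|t_+|^{2k}+|t_-|^{2k})$. The $b_\infty$ are bounded in $S(1,|dY|^2)$, so \eqref{eqClaim} holds.

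Suppose that $w(Z_\nu)$ is bounded. We may then omit the normalizing powers of $w(Z_\nu)$. By \eqref{eqLin} we may assume that $\psi_\pm\circ T_{Z_\nu}\to\ell_\pm$, where $\ell_\pm$ is affine with linear part $d\phi_\pm(\rho)$. Thus
$$a_\infty=\Theta_+(\ell_+)+\Theta_-(\ell_-).$$
By ($**$), an affine symplectic change of coordinates makes $\ell_+$ a function of $y$ alone. So Weyl quantization is multiplicative and order preserving on functions of $\ell_+$, and likewise on functions of $\ell_-$. It follows from \eqref{eqTheta} that
$$a_\infty^w\geq cH-2C\delta^{2k},\qquad H=(|\ell_+|^{2k})^w+(|\ell_-|^{2k})^w.$$
The two components singled out in ($**$) are unitarily equivalent to $y_1$ and $c'D_{y_1}$, with $|c'|\geq c_0$. The uncertainty principle gives
$$H\geq c_2>0,$$
with $c_2$ depending only on $c_0$ and $k$. Fix $\delta$ so that $4C\delta^{2k}\leq cc_2$. Then $a_\infty^w\geq cH/2$, and therefore
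$$(a_\infty^wv,v)\geq c_3\bigl(\|(\jp{\ell_+}^k)^wv\|_0^2+\|(\jp{\ell_-}^k)^wv\|_0^2\bigr).$$
On the other hand, $b_\infty$ is bounded in $S(\jp{\ell_+}^k+\jp{\ell_-}^k,|dY|^2)$. So $b_\infty=b_+\#\jp{\ell_+}^k+b_-\#\jp{\ell_-}^k$, where the symbols
$$b_\pm=\frac{b_\infty\jp{\ell_\pm}^k}{\jp{\ell_+}^k+\jp{\ell_-}^k}\,\#\,\jp{\ell_\pm}^{-k}$$
are bounded in $S(1,|dY|^2)$, uniformly in the sequence. This proves \eqref{eqClaim}.

By \eqref{eqMult} and \eqref{eqClaim}, Lemma \ref{lemPos} applies to $\overline{b'}\#a\#b'$. Together with \eqref{eqComm} it gives
$$c'\|b^wv\|_0^2\leq2\|Lv\|_\kappa\|G^wv\|_{-\kappa}+\|(a'\#b)^wv\|_0\|b^wv\|_0.$$
Since $w^k\leq C\jp\xi^\kappa$, we have $G\#b'\in S(\jp\xi^\kappa,g)$, whence $\|G^wv\|_{-\kappa}\leq C\|b^wv\|_0$. The symbol $a'\#b\in S(\jp\xi^\kappa,g)$ is rapidly decreasing near $\Gamma_0$. Hence
$$\|(a'\#b)^wv\|_0\leq C(\|e_0^wv\|_\kappa+\|v\|_{-1})$$
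for a suitable $e_0$ vanishing near $\Gamma_0$. Finally $\|v\|_0\leq C\|b^wv\|_0$, and \eqref{eqKey} follows.

For $\Gamma_1$ take $G\in S^0_{1,0}$ real and equal to the sign of $\beta$ near $\Gamma_1$. The limit symbols of $a$ are the constants $2|\beta(\rho)|$, and we conclude in the same way with $b=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSaddle}]
Choose $\theta_i\in S^0_{1,0}$ equal to $1$ near $\Gamma_i$ and to $0$ near $\Gamma_{1-i}$. Apply \eqref{eqKey} to $\theta_i^w\Lambda^{-s}u$, with $u$ supported where $\chi_K=1$. The operators $[L,\theta_i^w]$, $e_i^w\theta_i^w$ and $1-\theta_0^w-\theta_1^w$ have order $0$, and their symbols are rapidly decreasing near $\Gamma$. Hence
$$\|u\|_{-s}\leq C\bigl(\|P^*u\|_{-s-m+1+\kappa}+\|Eu\|_{-s+\kappa}+\|u\|_{-s-1}\bigr),$$
where $E$ has order $0$ and its wave front set is a compactly based cone disjoint from $\Gamma$.

By (H1), each point of that cone is noncharacteristic, or lies on a bicharacteristic that meets $T^*(\Omega\setminus K)$. We use the elliptic estimate in the first case. In the second we use the propagation estimate for real principal symbols, which allows any lower order terms (\cite[Thm.~26.1.4]{Ho}, \cite[Thm.~E.47]{DZ}). A finite covering bounds $\|Eu\|_{-s+\kappa}$ by the other two terms on the right, plus a norm of $u$ on a compact subset of $\Omega\setminus K$. So there is a compact neighborhood $K'$ of $K$ with
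\begin{equation}\label{eqApriori}
\|u\|_{-s}\leq C\bigl(\|P^*u\|_{-s-m+1+\kappa}+\|u\|_{-s-1}\bigr),\qquad\forall u\in C_0^\infty(K').
\end{equation}
On the closure of $C_0^\infty(K')$ for the graph norm, $P^*$ therefore has closed range and a finite-dimensional kernel. The Hahn--Banach theorem gives (i), for all $f$ orthogonal to that kernel.

For (ii) it suffices to remove the last term of \eqref{eqApriori} for $u$ supported in a small ball around $x_0$. If this were impossible, we would find $u_\nu$ with supports shrinking to $x_0$, such that $\|u_\nu\|_{-s}=1$ and $\|P^*u_\nu\|_{-s-m+1+\kappa}\to0$. A subsequence converges in $H^{-s-1}$ to some $u$, which is nonzero by \eqref{eqApriori}. It is supported at $x_0$, and $P^*u=0$. But the leading part of $P^*u$ is $p(x_0,D)$ applied to the leading part of $u$, so it is not zero. This contradiction and Remark \ref{remH2} prove (ii).

For (iii) let $\Gamma_0$ be the set of points of $\Gamma$ where $\sub(P)$ is real. Then $\kappa_0=0$, and the positive statements follow from (ii).

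Suppose finally that $\rho=(x_0,\xi_0)\in\Gamma_0$ and that the conclusion of (ii) holds with $\kappa=0$. Uniform boundedness gives $\|u\|_{-s}\leq C\|P^*u\|_{-s-m+1}$ for $u$ supported near $x_0$. Insert
\begin{equation}\label{eqPacket}
u_h(x)=h^{-n/2}e^{i\langle x-x_0,\xi_0\rangle/h^2}v\bigl((x-x_0)/h\bigr),
\end{equation}
with $v\in C_0^\infty$, and let $h\to0$. We get
$$\|v\|_0\leq C\|(Q_\rho^w+\sub(P)(\rho))v\|_0.$$
In suitable symplectic coordinates $Q_\rho=\langle By',\eta'\rangle+Q''(y'',\eta'')$, where the eigenvalues of $B$ have positive real parts. The flow $e^{tB}$ on $\{y'\neq0\}$ is conjugate to the translations on the product of $\R$ and a sphere. So the quantization of the first term has spectrum $\R$, and then so does $Q_\rho^w$. Since $Q_\rho^w$ is essentially self-adjoint on $C_0^\infty$ and $\sub(P)(\rho)$ is real, the last inequality is impossible.
\end{proof}

\section{Examples of strongly solvable symbols}\label{secExS}

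In the first three examples $P$ has the form \eqref{eqP}, with $A(x_0)$ invertible and $X_1,\ldots,X_N$ linearly independent at $x_0$. Near $x_0$,
$$\Sigma_2=\{\partial_\xi p=0\}=\{X_1=\cdots=X_N=0\},$$
so (H1) holds for $K=\{x_0\}$. We have $F_\rho=2\sum a_{jk}H_{X_j}\otimes dX_k$. Its nonzero eigenvalues are therefore those of $2AJ$, where
$$J=J(\rho)=\bigl[\{X_j,X_k\}(\rho)\bigr]_{1\leq j,k\leq N}.$$
The terms $X_0$, $X_{N+1}$ and $a_0$ are arbitrary throughout.

\subsection{Example 1.} Let $iX_1,\ldots,iX_N$ span a contact distribution. Then $n=N+1$, $\Gamma$ has two points, and $\det J>0$. If $\det A(x_0)<0$, the matrix $AJ$ has a negative eigenvalue. In particular
$$P=\sum_{j=1}^NX_j^*f_jX_j+X_{N+1}+iX_0+a_0,\qquad f_1(x_0)\cdots f_N(x_0)<0,$$
is $H^s$ to $H^{s+1-\varepsilon}$ locally solvable at $x_0$, for all $s$ and all $\varepsilon>0$. For $X_0=0$ this is a Schr\"odinger-type operator in the sense of \cite{FP2}, but the $X_j$ have no nonconstant first integral.

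\subsection{Example 2.} The eigenvalues need not be real. In $\R^5$, suppose that the only nonzero brackets at $\rho$ are $\{X_1,X_3\}=\{X_2,X_4\}=1$. For a real function $f$ let
$$p=X_1X_3+X_2X_4+f(x)(X_1X_4-X_2X_3).$$
This symbol has signature $(2,2)$, and the nonzero eigenvalues of $F_\rho$ are $\pm1\pm if(x_0)$. The conclusion of Example 1 holds.

\subsection{Example 3.} In $\R^6$ take $X_1=D_1$, $X_2=D_2$ and
$$X_3=D_3+x_1D_5+x_2D_6,\qquad X_4=D_4+x_1D_6-x_2D_5.$$
Let $A$ be diagonal, with entries $f_1,f_2>0>f_3,f_4$. Now $\Gamma$ is a circle, and $\im\sub(P)$, being odd in $\xi$, vanishes somewhere on it. The matrix $AJ$ is similar to a symmetric matrix, and $\det J=(\xi_5^2+\xi_6^2)^2\neq0$ on $\Gamma$. So $F_\rho$ has exactly two positive eigenvalues at each point of $\Gamma$, and $p$ is strongly solvable. This is a variable coefficient version of one of the ultrahyperbolic operators of \cite{BFM}.

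\subsection{Example 4.} In $\R^2$ let $p=\xi_1^2+a(x)\xi_2^2$, where
$$a(0)=0,\qquad da(0)=0,\qquad\partial_1^2a(0)<0.$$
The characteristics over $0$ are two double rays, at which $F_\rho$ has the eigenvalues $\pm(-2\partial_1^2a(0))^{1/2}$. Theorem \ref{thmSaddle}(iii) applies, although $\Sigma_2$ need not be a manifold. For $a=x_2^2-x_1^2$ the operator is elliptic in two sectors and hyperbolic in the other two.

\section{The center case}\label{secCenter}

We call $\rho=(x_0,\xi_0)\in\Sigma_2$ a \textit{nonresonant symplectic center} if the following hold.
\begin{itemize}
\item[(HC1)] Near $\rho$, $\Sigma_2$ is a symplectic manifold of dimension at least $4$, and $T_\rho\Sigma_2=\ker F_\rho$.
\item[(HC2)] In suitable linear symplectic coordinates $Y'=(y',\eta')\in\R^{2d}$ on the symplectic orthogonal of $T_\rho\Sigma_2$,
$$Q_\rho=\frac12\sum_{j=1}^d\omega_j(y_j^2+\eta_j^2),$$
and $\sum k_j\omega_j\neq0$ for all nonnegative integers $k_j$, not all zero.
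\end{itemize}
The $\omega_j$ may have different signs. When $Q_\rho$ is semidefinite, (HC2) follows from (HC1) and the phenomenon below is classical \cite{Sj}. The proof is a formal Grushin reduction, in which nonresonance replaces transversal ellipticity.

\begin{theorem}\label{thmCenter}
If there is a nonresonant symplectic center over $x_0$, then $p$ is not strongly solvable at $x_0$. More precisely, there is an operator $R$ of order $m-1$, with affine coefficients, such that $P+R$ is not locally solvable at $x_0$.
\end{theorem}

\begin{proof}
Let $p_1$ be the complex conjugate of $\sub(P+R)$, and let $\mathbf r\in T_\rho\Sigma_2$ be the radial vector. Since $m\geq2$, we can choose $R$ so as to prescribe $p_1(\rho)$ and $dp_1(\rho)$, subject only to Euler's relation $dp_1(\rho)\mathbf r=(m-1)p_1(\rho)$. We take $p_1(\rho)=-\frac12\sum\omega_j$.

Under the substitution \eqref{eqPacket}, the operator $h^{2m-2}(P+R)^*$ has the formal expansion $\sum_{j\geq0}h^jL_j^w$. The $L_j$ are polynomials, and
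$$L_0=Q_\rho+p_1(\rho),\qquad L_1=p^{(3)}+dp_1(\rho),$$
where $p^{(3)}$ is the cubic Taylor term of $p$ at $\rho$.

Complete $Y'$ by symplectic coordinates $Y''$ on $T_\rho\Sigma_2$. The change of coordinates is implemented by a metaplectic operator, which preserves $\mathcal S$. Let $\mathcal P$ be the space of polynomials times $e^{-|y|^2/2}$, which every $L_j^w$ preserves. Let $\Pi_0$ be the orthogonal projection onto the functions $e^{-|y'|^2/2}v(y'')$. On Hermite functions $L_0^w$ has the eigenvalues $\sum k_j\omega_j$. By (HC2), it vanishes on $\Pi_0\mathcal P$ and is bijective on $(1-\Pi_0)\mathcal P$.

On the range of $\Pi_0$ we have $\Pi_0L_1^w\Pi_0=\ell^w$, where
$$\ell(Y'')=\pi^{-d}\int L_1(Y',Y'')e^{-|Y'|^2}dY'.$$
Since $p$ vanishes to second order on $\Sigma_2$, we have $p^{(3)}(0,Y'')=0$. Terms odd in $Y'$ integrate to zero. Hence $\ell(Y'')=\ell_0(Y'')+dp_1(\rho)Y''$, where $\ell_0$ is a real linear form determined by $p$.

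So $\ell$ can be made any complex linear form that takes a certain real value at $\mathbf r$. Because $\dim\Sigma_2\geq4$, we can arrange that $\{\im\ell,\re\ell\}=1$. We then choose the coordinates $Y''$ so that $\ell=y_n+i\eta_n$. The operator $\ell^w=y_n+\partial_{y_n}$ annihilates $v_0=e^{-|y|^2/2}$ and maps $\Pi_0\mathcal P$ onto itself.

We can now solve in $\mathcal P$ the equations
$$L_0^wv_j+L_1^wv_{j-1}+\cdots+L_j^wv_0=0,\qquad j\geq1.$$
The $j$-th one is solvable for $v_j$ exactly when $\Pi_0$ annihilates the remaining terms. For $j=1$ this holds because $\ell^wv_0=0$. For $j\geq2$ we achieve it by adding to $v_{j-1}$ an element of $\Pi_0\mathcal P$, which does not affect the earlier equations.

Return to the original coordinates. Insert a long partial sum of $\sum h^jv_j$ in \eqref{eqPacket}, and multiply by a cutoff equal to $1$ near $x_0$. Given $N_1$ and a neighborhood $U$ of $x_0$, we obtain $u_h\in C_0^\infty(U)$ with
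$$\|u_h\|_0\to\|v_0\|_0>0,\qquad\|u_h\|_{N_1}=O(h^{-2N_1}),\qquad\|(P+R)^*u_h\|_{N_1}=O(h^{2N_1+1}).$$
By H\"ormander's lemma \cite[Lemma~6.1.2]{Ho0}, local solvability would give $U$, $N_1$ and $C$ such that
$$|(f,u)|\leq C\|f\|_{N_1}\|(P+R)^*u\|_{N_1},\qquad\forall f,u\in C_0^\infty(U).$$
This fails for $f=u=u_h$ when $h$ is small.
\end{proof}

\section{Examples on contact manifolds}\label{secExC}

We return to the setting of Example 1 of Section \ref{secExS}. The fields $iX_1,\ldots,iX_N$ span a contact distribution, $N=2d$, $A$ is invertible, and $J$ is the bracket matrix at one of the two points of $\Gamma$.

\subsection{Example 1.} Here the two theorems give a characterization.

\begin{corollary}\label{corIff}
Suppose that $A(x_0)$ lies outside a certain Lebesgue null set of symmetric matrices, which depends only on $J$. Then the operator \eqref{eqP} is locally solvable at $x_0$ for all $X_0$, $X_{N+1}$ and $a_0$ if and only if $A(x_0)J$ has an eigenvalue off the imaginary axis. The condition is sufficient for every $A(x_0)$.
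\end{corollary}

\begin{proof}
Sufficiency is Theorem \ref{thmSaddle}(iii). For necessity, discard the matrices $A$ for which $AJ$ has a multiple eigenvalue, or purely imaginary spectrum with rationally dependent frequencies. They lie in a countable union of analytic hypersurfaces. For the others, purely imaginary spectrum implies (HC2). Also (HC1) holds, since $J$ is invertible and $\dim\Sigma_2=N+2\geq4$. So Theorem \ref{thmCenter} applies.
\end{proof}

\subsection{Example 2.} Let $X_1,\ldots,X_{2d}$ be the standard left-invariant operators on the Heisenberg group, with $\{X_j,X_{j+d}\}=\tau$, the symbol of $D_t$. Consider
\begin{equation}\label{eqHeis}
P=\sum_{j,k=1}^{2d}a_{jk}X_jX_k+\alpha D_t+\sum_{j=1}^{2d}b_jX_j+a_0,
\end{equation}
where $A=(a_{jk})$ is real and symmetric, and $\alpha$, $b_j$, $a_0$ are complex. On $\Sigma_2$ we have $\sub(P)=\alpha\tau$.

Suppose that $A$ and $\alpha$ are constant and $b_j=a_0=0$. M\"uller and Ricci \cite{MR1} proved that solvability fails exactly when $\alpha$ is real, $AJ$ is semisimple with purely imaginary spectrum, and a Diophantine condition is violated. In particular it fails if, for $\tau=1$, the form $Q_\rho$ equals $\frac12\sum\omega_j(y_j^2+\eta_j^2)$ in symplectic coordinates and
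\begin{equation}\label{eqExc}
\alpha+\sum_j(k_j+\tfrac12)\omega_j=0\quad\text{for some integers }k_j\geq0.
\end{equation}
We can now say exactly which part of their theorem persists for variable coefficients, in the indefinite case.

\begin{corollary}\label{corFrozen}
Let $A_0$ be real, symmetric, invertible and indefinite, and let $\alpha_0\in\mathbb C$. All the operators \eqref{eqHeis} with $A(0)=A_0$ and $\alpha(0)=\alpha_0$ are locally solvable at $0$ if and only if $\alpha_0\notin\R$ or $A_0J$ has an eigenvalue off the imaginary axis.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem \ref{thmSaddle}. Suppose then that $\alpha_0$ is real and that $S=A_0J$ has purely imaginary spectrum.

Write $S=S_s+S_n$ for the Jordan decomposition in the symplectic Lie algebra. If $S_n\neq0$, the Jacobson--Morozov theorem gives an $\mathfrak{sl}_2$-triple in the centralizer of $S_s$, with nilpotent elements $S_n$ and $S_n'$. For $\varepsilon>0$, $S-\varepsilon S_n'$ is semisimple with purely imaginary spectrum.

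So $A_0$ is a limit of matrices whose forms are $\frac12\sum\omega_j(y_j^2+\eta_j^2)$. These are indefinite, and we may assume that $\omega_1/\omega_2$ is negative and irrational. The values of $\alpha$ satisfying \eqref{eqExc} are then dense in $\R$. Hence there are nonsolvable left-invariant operators with $(A_\nu,\alpha_\nu)\to(A_0,\alpha_0)$.

Take balls $B_\nu$ accumulating only at $0$, and cutoffs $\chi_\nu$ with disjoint supports, equal to $1$ on $B_\nu$. After passing to a rapidly convergent subsequence of $(A_\nu,\alpha_\nu)$, the coefficients
$$(A,\alpha)=(A_0,\alpha_0)+\sum_\nu\chi_\nu\,(A_\nu-A_0,\alpha_\nu-\alpha_0)$$
are smooth. With $b_j=a_0=0$, the operator \eqref{eqHeis} is locally solvable at no point of any $B_\nu$. Hence it is not locally solvable at $0$.
\end{proof}

\begin{remark}
We do not decide whether a fixed symbol is strongly solvable at a resonant center, or at a point with nontrivial imaginary Jordan blocks. Nor do we decide whether, for infinite $\Gamma$, the gap in (H2) can be replaced by the pointwise saddle condition.
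\end{remark}

\end{document}
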